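\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newenvironment{remark}[1][Remark]
  {\par\smallskip\noindent\emph{#1.} }{\par\smallskip}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\NH}{\mathcal N}
\newcommand{\Yb}{\breve Y}
\newcommand{\s}{\underline s}
\newcommand{\rr}{\underline r}
\newcommand{\ad}{\underline a}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
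\DeclareMathOperator{\pot}{pot}

\title[Fibers of Exponential Parameter Space]
{Fibers of Exponential Parameter Space:\\
Local Connectivity, Indifferent Parameters,\\
and Landing of Periodic Rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rempe and Schleicher showed that the bifurcation locus of the family $e^z+c$ is
not locally connected at any point of a parameter ray, and proposed triviality
of fibers as a substitute for the MLC conjecture. We show that their conjecture
is equivalent to local connectivity at all other points, and we prove it at
every parameter with an indifferent cycle.

Two further results lie behind this. Every fiber is compact and connected; in
particular, non-hyperbolic stable components are bounded. And whenever the
singular value does not escape, every repelling periodic point is the landing
point of a periodic ray, as conjectured by Rempe.
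\end{abstract}

\maketitle

\section{The Exponential Bifurcation Locus and Its Fibers}

The \emph{exponential map} $E_c\colon z\mapsto e^z+c$ has the single singular
value $c$, and its dynamics is governed by the \emph{singular orbit}
\[
 z_n=z_n(c):=E_c^n(c),\qquad n\ge0 .
\]
The \emph{bifurcation locus} $\B$ is the set of parameters at which the
functions $z_n$ do not form a normal family; the components of $\C\setminus\B$
are the \emph{stable components}. We call $c$ \emph{hyperbolic},
\emph{indifferent} or \emph{parabolic} if $E_c$ has an attracting, indifferent
or parabolic cycle, respectively. Conjecturally, all stable components consist
of hyperbolic parameters.

The \emph{escape locus} $\I:=\{c\colon z_n(c)\to\infty\}$ is a subset of $\B$
and is organized into curves \cite{FS,FRS}. Put $F(t):=e^t-1$. An
\emph{address} is a sequence $\s=s_1s_2\dots$ of integers. Whenever
\[
 t_{\s}:=\limsup_{n\to\infty}F^{-n}(2\pi|s_{n+1}|)
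\]
is finite, there is a \emph{parameter ray}
$G_{\s}\colon(t_{\s},\infty)\to\I$. These rays are pairwise disjoint injective
curves with $G_{\s}(t)\to\infty$ as $t\to\infty$. A ray \emph{lands} if it has
a finite limit as $t\searrow t_{\s}$. Every escaping parameter lies on a ray or
is the landing point of one. We write $\I_R$ for the union of all parameter
rays, and $\B^*:=\B\setminus\I_R$. The following definition and conjecture are
due to Rempe and Schleicher \cite{RS1}.

\begin{definition}[Fibers]
A \emph{separation line} is a Jordan arc in parameter space which tends to
$\infty$ at both ends and consists of hyperbolic parameters and finitely many
parabolic ones. It \emph{separates} two parameters if they lie in different
components of its complement. The \emph{extended fiber} $\Yb$ of $c$ consists
of the parameters that no such line separates from $c$, and
$Y:=\Yb\setminus\I_R$ is the corresponding \emph{fiber}. A fiber is
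\emph{trivial} if it is a single point.
\end{definition}

\begin{conjecture}[Triviality of fibers]\label{conj}
Every fiber of the exponential family is trivial.
\end{conjecture}

This conjecture implies density of hyperbolicity, and its analog for quadratic
polynomials is equivalent to local connectivity of the Mandelbrot set (MLC).
Hyperbolic parameters have trivial fibers, so only the others are of interest.
As in \cite{RS1}, a space is \emph{locally connected at a point} if this point
has arbitrarily small connected neighborhoods. The next statement collects
Theorems~2, 5, 7, 11 and 19 and Lemma~17 of \cite{RS1}.

\begin{theorem}[Rempe and Schleicher]\label{thm:RS}
The set $\B$ is connected, and it is not locally connected at any point of
$\I_R$.

The extended fiber $\Yb$ of a non-hyperbolic parameter is closed and connected
and contains no hyperbolic parameter. It meets a finite positive number of
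parameter rays, and contains these. The fiber $Y$ is either trivial or contains
uncountably many points of $\B$. The fiber of a point of $\B^*$ is trivial if
and only if each of its points is the landing point of a parameter ray.
\end{theorem}

Several questions were left open in \cite{RS1}. Nothing was known there about
local connectivity at points of $\B^*$. It was not known whether fibers are
closed, whether one parameter ray can accumulate on another, or whether
Conjecture~\ref{conj} forces all rays to land. Since then, Benini has proved
triviality of fibers at postsingularly finite parameters \cite{B1}, and
combinatorial rigidity for non-escaping, combinatorially non-recurrent
parameters \cite{B2}. These results do not apply to Siegel or Cremer
parameters, whose singular values are recurrent. In this article, we settle the
questions on closedness, accumulation and landing, characterize local
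connectivity in terms of fibers, and prove Conjecture~\ref{conj} at all
indifferent parameters.

\subsection*{Structure of the article}
Section~\ref{sec:results} states the results and relates them to earlier work.
All proofs are given in Section~\ref{sec:proofs}, where we also list the known
facts on which they rely.

\section{Local Connectivity, Trivial Fibers and Landing of Rays}
\label{sec:results}

\subsection*{Local connectivity of the bifurcation locus}
For the Mandelbrot set, triviality of a fiber is equivalent to local
connectivity at all of its points \cite[Theorem~10]{RS1}. The same holds in the
exponential family, although local connectivity fails on the dense subset
$\I_R$ of $\B$.

\begin{theorem}[Trivial fibers and local connectivity]\label{thm:lc}
Let $Y$ be the fiber of $c\in\B^*$. If $Y$ is trivial, then $\B$ is locally
connected at $c$. Otherwise, $\B$ is locally connected at only finitely many of
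the uncountably many points of $Y\cap\B$.
\end{theorem}

\begin{corollary}[Exponential MLC]\label{cor:mlc}
The following are equivalent.
\begin{enumerate}
\item All fibers are trivial.
\item $\B$ is locally connected precisely at the points of $\B^*$.
\item Every parameter ray lands, and every point of $\B^*$ is a landing point.
\end{enumerate}
\end{corollary}

In particular, the purely topological statement (b) implies density of
hyperbolicity. Rempe and Schleicher raised (b) as a possibility, and suggested
that (a) and (c) should be equivalent.

\subsection*{Indifferent parameters}
Yoccoz proved that the Mandelbrot set is locally connected at indifferent
parameters \cite{H}. His proof uses the Pommerenke--Levin--Yoccoz inequality,
which degenerates as the degree tends to infinity. The conclusion nevertheless
survives.

\begin{theorem}[Indifferent fibers are trivial]\label{thm:indifferent}
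Every indifferent parameter $c$ has trivial fiber. Hence $\B$ is locally
connected at $c$, and $c$ is the landing point of a parameter ray.
\end{theorem}

\begin{remark}[Remark 1]
There is no condition on the rotation number.
\end{remark}
\begin{remark}[Remark 2]
Triviality of parabolic fibers was announced in \cite{RS1}, and a manuscript by
Benini and Rempe on this case is cited in \cite{B2}. We know of no published
proof, so we include one, without claiming priority for this case.
\end{remark}

\subsection*{The shape of a fiber}
Both theorems depend on the following description, which holds for all fibers.

\begin{theorem}[Fibers are compact and connected]\label{thm:compact}
Let $\Yb$ be the extended fiber of a non-hyperbolic parameter. Then $Y$ is
compact and connected. Every ray $G_{\s}\subset\Yb$ is relatively open in
$\Yb$, and $\operatorname{dist}(G_{\s}(t),Y)\to0$ as $t\searrow t_{\s}$. All
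these rays have the same value of $t_{\s}$, and if this value is positive, then
$Y$ is trivial.

In particular, no parameter ray accumulates at $\infty$ or at a point of $\I_R$
as $t\searrow t_{\s}$, and every non-hyperbolic stable component is bounded.
\end{theorem}

Thus the configuration of \cite[Figure~5]{RS1} does not occur. Boundedness of
non-hyperbolic components was proposed in \cite{RS2}, where it is shown that
such a component contains no curve to $\infty$.

\subsection*{Periodic rays at repelling points}
The following theorem takes the place of the Pommerenke--Levin--Yoccoz
inequality. It is the analog of Douady's landing theorem for polynomials with
connected Julia sets.

\begin{theorem}[Landing at repelling periodic points]\label{thm:landing}
If $c\notin\I$, then every repelling periodic point of $E_c$ is the landing
point of a periodic dynamic ray.
\end{theorem}

This was conjectured by Rempe \cite{R}, who proved it up to at most one
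exceptional cycle. He also showed that it is equivalent to the statement that
the wake of a hyperbolic component $W$ consists only of $\ovl W$, the subwakes
of $W$, and parameter rays. Benini and Lyubich \cite{BL} proved it for bounded
singular orbits; the general case is listed as open in \cite[Section~13]{BeR}.
The hypothesis cannot be dropped, as the example $c=0$ shows \cite{BeR}.

\subsection*{What remains open}
We do not prove Conjecture~\ref{conj} in full. In particular, we do not obtain
the analog of Yoccoz's theorem for recurrent non-renormalizable maps all of
whose cycles are repelling.

\section{Proofs}\label{sec:proofs}

We write $D(z,r)$ for Euclidean disks and $\sigma$ for the shift on addresses.
Besides Theorem~\ref{thm:RS}, we use the following known facts.

\smallskip
\noindent(A) \emph{Rays} \cite{SZ1,FS,FRS}.
If $c=G_{\s}(t)$, then $z_n=F^n(t)+2\pi is_{n+1}+o(1)$. If $c\notin\I$, then
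there are pairwise disjoint injective \emph{dynamic rays}
$g_{\s}\colon(t_{\s},\infty)\to\C$ with
$E_c(g_{\s}(t))=g_{\sigma(\s)}(F(t))$. The preimages of $g_{\s}$ are the rays
$g_{k\s}$, $k\in\Z$, and the vertical order of rays is the lexicographic order
of their addresses. If $|s_k|\le S$ for all $k$ and $e^t\ge4+4\pi S+2|c|$, then
\begin{equation}\label{eq:ray}
 |g_{\s}(t)-t-2\pi is_1|\le1,\qquad
 g_{\s}(t)=\Log\bigl(g_{\sigma(\s)}(F(t))-c\bigr)+2\pi is_1 .
\end{equation}
(The rays are constructed by iterating the second formula, which preserves the
first inequality.) Among addresses bounded by $S$, the ray $g_{\s}$ depends
continuously on $\s$, locally uniformly in $t>0$.

\smallskip
\noindent(B) \emph{Periodic points} \cite{ELy,R}.
There is at most one non-repelling cycle, and a parabolic cycle has only one
cycle of attracting petals. If $c\notin\I$, then every periodic dynamic ray
lands at a repelling or parabolic periodic point. In the repelling case, for
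nearby parameters the ray lands at the continuation of this point, and the
closed ray moves continuously.

\smallskip
\noindent(C) \emph{Hyperbolic components} \cite{RS2,RS3,R}.
On a hyperbolic component $W$, any logarithm of the multiplier extends to a
homeomorphism from the closure of $W$ in the sphere to the closed left half
plane, fixing $\infty$. At $\partial W$, the attracting cycle converges to an
indifferent one. Indifferent parameters are dense in $\B$, and each lies on the
boundary of one or two hyperbolic components. A common boundary point of two
components is the unique \emph{root} of the one with larger period; two
parameter rays land there and separate the two components. The lines
$\im c\in\pi+2\pi\Z$ are hyperbolic except for one parabolic parameter, at
$\re c=1$.

\smallskip
\noindent(D) \emph{Landing of parameter rays.}
Every parabolic parameter and every postsingularly finite parameter is the
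landing point of a parameter ray. The first statement is proved in \cite{S1};
see also \cite[Theorem~1.3]{S2} and \cite{R}. The second is
\cite[Corollary~3.5]{LSV}.

\smallskip
Let $G\subsetneq\C$ be a simply connected domain, with hyperbolic distance
$d_G$ of curvature $-1$. If $v$ is univalent on $G$ and omits $b$, then Koebe's
theorem gives
\begin{equation}\label{eq:koebe}
 |\log(v(z)-b)-\log(v(w)-b)|\le2\,d_G(z,w).
\end{equation}
In particular, every branch of $E_c^{-m}$ on $G$, $m\ge1$, is $2$-Lipschitz
with respect to $d_G$. Also, every holomorphic function $h$ on $G$ satisfies
\begin{equation}\label{eq:dirichlet}
 |h(z)-h(w)|^2\le\frac{d_G(z,w)}{\pi}\int_G|h'|^2 .
\end{equation}
Indeed, for $G=\D$, $w=0$ and $h=\sum a_nz^n$, the left side is at most
$\sum n|a_n|^2\cdot\sum|z|^{2n}/n$.

\subsection*{Landing at repelling points}
As for polynomials \cite{ELe,H}, we compare length and area on the quotient
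torus of the periodic point. The idea of following fundamental segments of rays
until one of them repeats is used in \cite{BL,BeR}. To pull back without a
bound on the singular orbit, we use the following observation.

\begin{lemma}[Screens]\label{lem:screen}
If $c\notin\I$, then there are arbitrarily large $T$ with the following
property: whenever $\re z_m>T$, there is $n<m$ with $|z_n|\ge T^5$.
\end{lemma}
\begin{proof}
This is clear if the singular orbit is bounded. Otherwise, call $n$ a record if
$|z_n-c|>|z_j-c|$ for all $j<n$. There are infinitely many records. Since
$c\notin\I$, there are infinitely many records $n$ for which $n+1$ is not a
record. For these, put $T:=\log|z_n-c|$. Then $\re z_j=\log|z_{j+1}-c|\le T$
for all $j\le n$, while $|z_n|\ge e^T-|c|\ge T^5$ if $n$ is large.
\end{proof}

We call such a number $T$ a \emph{screen}. Given $T$, let $H:=\{\re z>T\}$ and
$x:=2T$, and let $B_r$ be the hyperbolic ball in $H$ of radius $r$ around $x$.

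\begin{lemma}[Pulling back behind a screen]\label{lem:pullback}
Let $T$ be a sufficiently large screen and $N\le T^5$. Suppose that
$w_0\in B_T$, and that $E_c(w_m)=w_{m-1}$ and $|w_m|\le T^4$ for $1\le m\le N$.
Then the branches $\psi_m$ of $E_c^{-m}$ with $\psi_m(w_0)=w_m$ are defined on
$B_{5T}$, and $\operatorname{diam}\psi_m(B_{4T})\le18T$, for $1\le m\le N$.
\end{lemma}
\begin{proof}
Let $\chi\colon\D\to H$ be conformal with $\chi(0)=w_0$. Put $\eps:=e^{-T^2}$
and $G_m:=\chi\bigl(D(0,(1-\eps)^m)\bigr)$. Then $G_{m+1}$ is a ball around
$w_0$ of radius at most $T^2+1$ in the metric of $G_m$. Furthermore, $G_N$
contains the ball in $H$ of radius $T^2-5\log T$ around $w_0$, and hence
contains $B_{5T}$.

Suppose that $m<N$ and that $\psi_0=\mathrm{id},\dots,\psi_m$ are defined on
$G_m$. By \eqref{eq:koebe},
\[
 |\psi_j|\le T^4+2T^2+2<T^5\quad\text{on $G_{m+1}$, for $1\le j\le m$.}
\]
If $c=\psi_m(w)$ for some $w\in G_{m+1}$, then $z_m=w\in H$. So there is $n<m$
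with $|\psi_{m-n}(w)|=|z_n|\ge T^5$, a contradiction. Thus $\psi_m$ omits $c$
on $G_{m+1}$, and $\psi_{m+1}$ is defined there. The last claim follows from
\eqref{eq:koebe}, since $B_{4T}$ has diameter at most $9T$ in the metric of
$B_{5T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:landing}]
\emph{(Landing at repelling periodic points.)}
Write $E=E_c$, and let $\alpha$ be a repelling point of period $p$ and
multiplier $\lambda$. Choose a bounded neighborhood $U$ of $\alpha$, a branch
$L\colon U\to U$ of $E^{-p}$ and a conformal map $\kappa\colon U\to\D$ with
$\kappa(\alpha)=0$ and $\kappa\circ L=\kappa/\lambda$. Let $T$ be a large
screen. All constants below are independent of $T$. Put $B:=B_{4T}$ and
$x':=E(x)\in B_{3T}$.

\smallskip
\emph{Step 1: a chain of inverse branches.}
Fix $b$ large, so that the rectangle
$Q:=\{\log(b-|c|)\le\re z\le b,\ |\im z|\le\pi\}$ does not contain $c$. At most
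$2T$ applications of $w\mapsto\Log(w-c)$ take $x$ into $Q$. Since $\alpha$ lies
in the Julia set and $c$ is the only exceptional value, a fixed iterate maps
$U$ over $Q$. So there are $y\in U$ and $j_0=O(T)$ with $E^{j_0}(y)=x$, all
intermediate points having modulus $O(T)$. Set
\[
 M:=\lfloor T^2\rfloor,\qquad J:=\lfloor T^4\rfloor,\qquad N:=j_0+pJ\le T^5 .
\]
For $0\le k\le M$, we construct branches $\Phi_k$ of $E^{-(N-k)}$ on $B_{5T}$
and points $x_k=x+2\pi ia_k\in B_T$, with $a_k\in\Z$ and $a_0=0$, such that
\[
 \Phi_0(x_0)=L^J(y),\qquad \Phi_{k+1}(x_{k+1})=\Phi_k(x'),
\]
and
\begin{equation}\label{eq:bounded}
 |E^j\circ\Phi_k|\le C(k+1)T\le T^4\quad\text{on $B$, for $0\le j<N-k$.}
\end{equation}
For $k=0$, apply Lemma~\ref{lem:pullback} to the orbit from $L^J(y)$ to $x$.
Given $\Phi_k$, let $x_{k+1}:=E^{N-k-1}(\Phi_k(x'))$. This is a preimage of
$x'$, so it lies in $x+2\pi i\Z$. Its modulus is at most $T^4$, so it lies in
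$B_T$. Now apply Lemma~\ref{lem:pullback} to the orbit from $\Phi_k(x')$ to
$x_{k+1}$. This gives $\Phi_{k+1}$ and increases the bound in
\eqref{eq:bounded} by at most $18T$.

The cycle of $\alpha$ lies outside $H$, so each $\Phi_k$ omits $\alpha$. By
\eqref{eq:koebe},
\[
 |\Phi_k-\alpha|\le e^{18T(M+1)}\,|L^J(y)-\alpha|\quad\text{on $B$.}
\]
The right side tends to $0$ as $T\to\infty$. Hence
$\Phi_k(B)\subset U\setminus\{\alpha\}$, and we can define
$h_k:=\log(\kappa\circ\Phi_k)$ on $B$.

\smallskip
\emph{Step 2: the chain repeats.}
We claim that
\begin{equation}\label{eq:repeat}
 \Phi_k=L^i\circ\Phi_{k+q}\quad\text{on $B$, for some $k\ge0$ and $q=pi>0$
 with $k+q\le M$.}
\end{equation}
Suppose not, and consider the map $(k,w)\mapsto\kappa(\Phi_k(w))$ from
$\{0,\dots,M\}\times B$ to the torus $\C^*/\langle\lambda\rangle$.

This map is at most two-to-one. Indeed, if three distinct pairs $(k,w)$ have
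the same image, then there is a point $u$ which, for each of them, has the form
$u=L^i(\Phi_k(w))$ with some $i\ge0$. The orbit of $u$ reaches $w\in H$ at time
$n=pi+N-k$. All earlier points have modulus at most $T^4$ by
\eqref{eq:bounded}. So up to time $n-2$ their real parts are at most
$\log(T^4+|c|)<T$. Thus the orbit first enters $H$ at time $n-1$ or $n$, and
two of the three pairs must have the same value of $n$. These two have the same
$w$, and hence different $k$. The corresponding maps $L^i\circ\Phi_k$ are
branches of $E^{-n}$ which agree at $w$, so they coincide. This gives
\eqref{eq:repeat}, contrary to our assumption.

The torus has area $2\pi\log|\lambda|$ in the metric $|d\zeta/\zeta|$.
Therefore $\sum_k\int_B|h_k'|^2\le4\pi\log|\lambda|$. Since
$d_B(x_k,x')=O(T)$, inequality \eqref{eq:dirichlet} and Cauchy--Schwarz give
\[
 \log|\kappa(\Phi_M(x'))|-\log|\kappa(L^J(y))|
 \le\sum_{k=0}^M|h_k(x')-h_k(x_k)|=O(\sqrt{MT})=O(T^{3/2}).
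\]
On the other hand, points of $L^i(U)$ stay outside $H$ up to time $pi$, while
$\Phi_M(x')$ is in $H$ at time $N-M$. So $\Phi_M(x')\notin L^i(U)$ for
$i=\lceil(N-M)/p\rceil$. The left side above is thus at least
\[
 (J-i)\log|\lambda|\ge\Bigl(\frac{M-j_0}{p}-1\Bigr)\log|\lambda|,
\]
which has order $T^2$. For large $T$, this contradiction proves
\eqref{eq:repeat}.

\smallskip
\emph{Step 3: the periodic ray.}
Define addresses $\s^k:=\ovl{a_{k+q}\dots a_{k+1}}$ and
$\s^{j+1}:=a_{j+1}\s^j$ for $k\le j<k+q$, so that $\s^{k+q}=\s^k$. Their
entries are bounded by $T^4$. By \eqref{eq:ray}, the segment
$g_{\s^j}([x,F(x)])$ lies in $B$ and ends in $D(x',T^5)$. On this disk,
\[
 \Phi_j(w)=\Phi_{j+1}\bigl(\Log(w-c)+2\pi ia_{j+1}\bigr),
\]
since both sides are inverse branches of the same iterate and agree at $x'$.
Hence $\Phi_j(g_{\s^j}(F(x)))=\Phi_{j+1}(g_{\s^{j+1}}(x))$.

The ray segments $\Phi_j(g_{\s^j}([x,F(x)]))$, $k\le j<k+q$, therefore fit
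together to a segment $g_{\rr}([t,F^q(t)])\subset U$ of a single ray. By
\eqref{eq:repeat}, its endpoints satisfy $g_{\rr}(t)=L^i(g_{\rr}(F^q(t)))$.
Applying $E^q$ shows that $\sigma^q(\rr)=\rr$. By uniqueness of lifts, $L^{im}$
maps this segment to $g_{\rr}([F^{-qm}(t),F^{-q(m-1)}(t)])$ for every $m\ge1$.
So $g_{\rr}$ lands at $\alpha$.
\end{proof}

\subsection*{Growth of singular orbits along connected sets}
We now turn to parameter space. Suppose that $z_n$ lies far above
$z_0,\dots,z_{n-1}$. Then, near $z_n$, the iterate $E_c^{n+1}$ resembles a map
$u\mapsto\Lambda e^u$. If $z_n$ moves a long way vertically, then $\Lambda$
turns around $0$ and crosses the negative axis, where a non-repelling cycle
appears. The next two lemmas make this precise. The mechanism by which a visit
far to the left creates an attracting cycle goes back to Baker and Rippon
\cite{BaR}.

\begin{lemma}[A perturbed negative axis]\label{lem:axis}
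There is $A>0$ with the following property. Let $h$ be univalent on
$\{\im u>-A\}$, with $h(0)=0$ and $h'(0)=1$. Then there is a curve
$\Gamma_h\colon(0,\infty)\to\C^*$, with $\Gamma_h(x)$ continuous in $(h,x)$,
such that:
\begin{enumerate}
\item $\Gamma_h(x)=h(-x)$ for $x\notin[2,3]$, and both $\Gamma_h(x)$ and
$h(-x)$ have negative real part for $x\le3$;
\item if $\Lambda$ lies on $\Gamma_h$, then $f(u):=h^{-1}(\Lambda e^u)$ has an
attracting cycle, or a fixed point of multiplier $-1$ in $D(-1,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $A\ge2$ and first treat $\Lambda=h(-x)$ with $x$ large. By Koebe's
distortion theorem, $|\Lambda|\le x^k$ and $|h'(-x)|\ge x^{-k}$, where $k$ is
an absolute constant. Put $r:=x^{-2k}/8$. For $|u|<r$ we have
$|\Lambda e^u-\Lambda|<x^{-k}/4$, so $f(u)\in D(-x,1)$ by the one-quarter
theorem. Then $|\Lambda e^{f(u)}|\le x^ke^{1-x}<r/8$, so $|f^2(u)|<r/2$. Thus
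there is an absolute constant $x_0>3$ such that $f$ has an attracting cycle
whenever $x\ge x_0$.

For $x\le x_0$, we use that $h\to\mathrm{id}$ locally uniformly as
$A\to\infty$. By (C), the map $f_x(u):=-xe^u$ has an attracting cycle for all
$x\ge0$ except $x=e$. The map $f_e$ has the fixed point $-1$ with multiplier
$-1$, and this is a triple fixed point of $f_e^2$.

Let $f$ be holomorphic and sufficiently close to $f_e$ near $-1$, and suppose
that its fixed point near $-1$ has real multiplier $\mu\ne-1$. We claim that
$f$ has an attracting cycle. This is clear for $\mu>-1$. For $\mu<-1$, the
other two fixed points of $f^2$ near $-1$ form a cycle, say of multiplier
$\nu$. By the fixed point formula \cite[\S12]{M}, applied on a fixed small
circle around $-1$,
\[
 \frac1{1-\mu^2}+\frac2{1-\nu}=\frac1{2\pi i}\oint\frac{du}{u-f^2(u)}=O(1).
\]
Since $\mu^2-1$ is small and positive, we get $\re\frac1{1-\nu}>\frac12$, that
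is, $|\nu|<1$.

For $x$ near $e$, let $\mu(x)$ be the real fixed point of $f_x$; it equals its
own multiplier. Fix a small $\delta>0$. For $|x-e|\le2\delta$ and large $A$,
let $u$ be the solution of $h(u)/h'(u)=\mu(x)$ near $\mu(x)$, and put
$\Lambda_h(x):=h(u)e^{-u}$. For $\Lambda=\Lambda_h(x)$, the point $u$ is fixed
by $f$ with multiplier $\mu(x)$. Moreover, $\Lambda_h(x)\to-x$ as $A\to\infty$.

Let $\Gamma_h(x)$ be $\Lambda_h(x)$ for $|x-e|\le\delta$ and $h(-x)$ for
$|x-e|\ge2\delta$, and interpolate linearly between these two functions for the
remaining $x$. For large $A$, property (a) holds, and (b) holds for
$|x-e|\le\delta$ by the claim. For $x\le x_0$ with $|x-e|\ge\delta$, the
attracting cycle of $f_x$ persists, uniformly by compactness.
\end{proof}

We call a cycle of multiplier $-1$ a \emph{flip cycle}. The \emph{sum} of a
cycle is the sum of its points; note that this is a logarithm of its
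multiplier.

\begin{lemma}[Barriers]\label{lem:barrier}
There is an absolute constant $C$ with the following property. Let $K$ be a
connected set of non-hyperbolic parameters, let $n\ge1$, and suppose that
$|\im z_j|\le R$ on $K$ for $0\le j<n$. Let $y\ge C(2^n+nR)$. If $\im z_n$
takes a value $\le y$ and a value $\ge2y$ on $K$, then some $c\in K$ with
$y<\im z_n(c)<2y$ has a flip cycle of period $n+1$ whose sum has modulus at
least $y/2$.
\end{lemma}
\begin{proof}
Let $K_0:=\{c\in K\colon y\le\im z_n\le2y\}$. The singular values of $E_c^n$
are $z_0,\dots,z_{n-1}$. So for $c\in K_0$, the branch $\psi$ of $E_c^{-n}$
with $\psi(z_n)=c$ is defined on $\{\im z>R\}$, and it depends continuously on
$c$. Put
\[
 h(u):=\frac{\psi(z_n+u)-c}{\psi'(z_n)},\qquad
 \zeta:=z_0+\dots+z_n,\qquad\Lambda:=e^\zeta=\frac{e^{z_n}}{\psi'(z_n)} .
\]
For large $C$, Lemma~\ref{lem:axis} applies to $h$. Wherever
$f(u)=h^{-1}(\Lambda e^u)$ is defined, we have $E_c^{n+1}(z_n+u)=z_n+f(u)$.

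We first bound the winding of $\Gamma_h$. For a regular curve $\beta$, let
$\vartheta(\beta)$ be the total variation of $\arg\beta'$. If $\beta$ avoids
$c$, then the total variation of $\arg(\beta-c)$ is at most
$\vartheta(\beta)+\pi$. This classical inequality follows by integrating over
all lines through $c$: between two intersections with such a line, $\beta$ has
a tangent parallel to it. Consequently,
$\vartheta(\log(\beta-c))\le2\vartheta(\beta)+\pi$. Pulling back the half-line
$x\mapsto z_n-x$ through $n$ steps gives a curve with $\vartheta\le(2^n-1)\pi$.
So $\arg h(-x)$ varies by at most $2^n\pi$ for $x>0$.

Let $\eta_c$ be the branch of $\log\Gamma_h$ with $\im\eta_c(x)\to(2m+1)\pi$ as
$x\to0$, where $m\in\Z$ is fixed with $|(2m+1)\pi-3y/2|\le\pi$. For large $C$,
\[
 |\im\eta_c-3y/2|\le y/16,\qquad|\im\zeta-\im z_n|\le y/16 .
\]
The curve $\eta_c$ depends continuously on $c\in K_0$. Its real part tends to
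$-\infty$ as $x\to0$, and to $+\infty$ as $x\to\infty$ because
$E_c^n(\psi(z_n-x))\to\infty$. Both limits are locally uniform in $c$.

Suppose that $\zeta(c)\notin\eta_c$ for all $c\in K_0$. Then the total change
of $\arg(\eta_c(x)-\zeta(c))$, as $x$ runs from $0$ to $\infty$, is a
continuous function $K_0\to\pi+2\pi\Z$. It equals $\pi$ where
$\im z_n\ge7y/4$, and $-\pi$ where $\im z_n\le5y/4$. So it extends to a locally
constant function on $K$ which takes both values. This is impossible.

Hence $\zeta(c)\in\eta_c$ for some $c\in K_0$. Then $y<\im z_n<2y$, and
$\Lambda$ lies on $\Gamma_h$. Since $c$ is not hyperbolic, $E_c^{n+1}$ has a
fixed point of multiplier $-1$ in $D(z_n,2)$. By \eqref{eq:koebe}, the next $n$
points of its orbit lie within distance $1$ of $z_0,\dots,z_{n-1}$. So its
period is $n+1$, and the sum of the cycle has imaginary part at least
$y-2-n(R+1)\ge y/2$.
\end{proof}

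For a sequence $b_n\ge0$, put $\pot(b_n):=\limsup F^{-n}(b_n)$. If $0<t<t'$,
then both $F^n(t)$ and $F^n(t')/F^n(t)$ grow faster than $C^nn!$, for every
$C\ge1$. So $\pot(b_n)$ is unchanged if $b_n$ is replaced by
$C^nn!\,(1+\max_{j\le n}b_j)$.

\begin{corollary}[Imaginary parts on connected sets]\label{cor:growth}
For every nondecreasing sequence $b_n\ge1$ there is a nondecreasing sequence
$R_n$ with $\pot(R_n)=\pot(b_n)$ and the following property. Let $K$ be a
connected set of non-hyperbolic parameters such that
\begin{enumerate}
\item $|\im c|\le b_0$ on $K$;
\item some $c_*\in K$ satisfies $|\im z_n(c_*)|\le b_n$ for all $n$;
\item for each $n\ge1$, at most one parameter in $K$ has a flip cycle of period
$n+1$ whose sum has modulus at least $b_n$.
\end{enumerate}
Then $|\im z_n|\le R_n$ on $K$ for all $n$.
\end{corollary}
\begin{proof}
Put $R_0:=b_0$ and $R_n:=4y_n$, where $y_n:=C(2^n+nR_{n-1})+2b_n$. Then
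$b_n\le R_n\le C_1^nn!\,b_n$ for a constant $C_1$. Suppose that the bound holds
for all $j<n$, but $\im z_n>R_n$ somewhere on $K$. Lemma~\ref{lem:barrier},
applied with $y=y_n$ and with $y=2y_n$, gives two distinct parameters, which
contradict (c). Negative imaginary parts are treated by complex conjugation.
\end{proof}

Put $\rho_n(c):=\max_{j\le n}|z_j(c)|$, and define the \emph{potential} of $c$
by $\tau(c):=\pot(\rho_n(c))$. By (A), the parameter $c=G_{\s}(t)$ satisfies
$\tau(c)=t$ and $\pot(|\im z_n|)=t_{\s}$.

\begin{lemma}[Potentials]\label{lem:potential}
The potential is finite and has the following properties.
\begin{enumerate}
\item If $t>\tau(c_0)$, then there are a disk $V$ around $c_0$ and a
nondecreasing sequence $b_n$ with $\pot(b_n)=t$ such that $|E_c^n(z)|\le b_n$
for all $c,z\in V$ and all $n$. In particular, $\tau$ is upper semicontinuous.
\item If $\tau(c)>0$, then $c\in\I$.
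\item Let $R_n$ be nondecreasing and $t>\pot(R_n)$. Let $c_k$ be non-hyperbolic
parameters with $|\im z_n(c_k)|\le R_n$ for all $n$ and $k$. If $c_k\to\infty$,
or if $c_k\to c$ with $\tau(c)>t$, then $\tau(c_k)\ge t$ for all large $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_n(c,z):=\max(|c|,|z|,\dots,|E_c^n(z)|)$, so that
$\rho_n(c)=\rho_n(c,c)$. Then $\rho_{n+1}\le e^{\rho_n}+\rho_n$. Hence, if
$F^n(t)\ge4$, the inequality $2\rho_n\le F^n(t)$ persists for all later $n$.
This shows that $F^{-n}(\rho_n(c))$ converges to a finite limit. If
$t>\tau(c_0)$, then the inequality holds strictly at $(c_0,c_0)$ for some such
$n$, and hence nearby. This proves (a). If $\tau(c)>0$, choose
$t<\tau(c)<t'<F(t)$. Then $\rho_{n+1}>F^{n+1}(t)>F^n(t')>\rho_n$ for large $n$.
So $|z_{n+1}|=\rho_{n+1}\to\infty$, which proves (b).

For (c), choose $n_1$ such that, for all $n\ge n_1$ and $\rho\ge2F^n(t)$,
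\[
 \rho\ge1,\qquad R_n\le\rho/4,\qquad 3\rho/4>1+n\log(6\rho),\qquad
 e^{3\rho/4}-\rho\ge2e^{\rho/2}.
\]
In both cases of (c), there is $n\ge n_1$ with $\rho_n(c_k)\ge2F^n(t)$ for all
large $k$. So it suffices to show that this inequality passes from $n$ to
$n+1$.

Let $\rho:=\rho_n(c_k)=|z_j|$, where $j\le n$. Then $|\re z_j|\ge3\rho/4$.
Suppose that $\re z_j<0$. For $i<j$ we have $|E_{c_k}'|\le6\rho$ on $D(z_i,1)$,
because $|E_{c_k}'(z_i)|=|z_{i+1}-c_k|\le2\rho$. So $E_{c_k}^{j+1}$ maps
$D(c_k,(6\rho)^{-j})$ into the smaller disk $D(c_k,e^{1-3\rho/4})$. Then $c_k$
is hyperbolic, a contradiction. Thus $\re z_j\ge3\rho/4$, and
\[
 \rho_{n+1}\ge|z_{j+1}|\ge e^{3\rho/4}-\rho\ge2e^{\rho/2}\ge2F^{n+1}(t).
 \qedhere
\]
\end{proof}

\subsection*{The shape of a fiber}
Call a separation line \emph{simple} if it contains exactly one parabolic
parameter and its two halves lie in different hyperbolic components. As noted
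in \cite{RS1}, simple lines suffice to separate non-hyperbolic parameters.
Indeed, join each hyperbolic stretch of a given line to $\infty$ within its
component. Modulo $2$ and up to homotopy within closures of components, this
writes the line as a sum of simple ones, and one of these must separate.

\begin{lemma}[Special parameters in a fiber]\label{lem:finite}
The extended fiber $\Yb$ of a non-hyperbolic parameter $c_0$ contains only
finitely many parameters which are parabolic, postsingularly finite, or in
$\I\setminus\I_R$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:RS}, it suffices to show that each such parameter
$c_1\ne c_0$ is the landing point of a ray in $\Yb$. Some ray lands at $c_1$,
by (D) or by the description of $\I$. If it is not in $\Yb$, then a simple line
separates it from $c_0$, and this line must pass through $c_1$. So $c_1$ is a
common boundary point of two hyperbolic components. By (C), two rays land at
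$c_1$, and they lie on different sides of every simple line through $c_1$. All
these lines divide the non-hyperbolic parameters in the same way, since
hyperbolic components are Jordan domains. The ray on the side of $c_0$
therefore belongs to $\Yb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
\emph{(Fibers are compact and connected.)}
By (C), $\im c$ is bounded on $\Yb$. By Lemma~\ref{lem:finite}, only finitely
many parameters in $\Yb$ have flip cycles. So Corollary~\ref{cor:growth}
applies to $K=\Yb$ and any $c_*\in\Yb$, with
$\pot(b_n)=\pot(|\im z_n(c_*)|)$. It follows that this number has the same
value $t_0$ for all $c_*\in\Yb$, and that $|\im z_n|\le R_n$ on $\Yb$ for a
sequence with $\pot(R_n)=t_0$. In particular, $t_{\s}=t_0$ for every ray
$G_{\s}\subset\Yb$, and $\tau\ge t_0$ on $\Yb$.

By Lemma~\ref{lem:potential}(a) and (c), the function
$\tau\colon\Yb\to[t_0,\infty)$ is continuous and proper. On the rays we have
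$\tau>t_0$. Conversely, a point of $\Yb$ with $\tau>t_0$ escapes, by
Lemma~\ref{lem:potential}(b). If it were not on a ray, it would be the landing
point of a ray in $\Yb$, and continuity would give $\tau=t_0$. Hence
\begin{equation}\label{eq:Y}
 Y=\{c\in\Yb\colon\tau(c)=t_0\}.
\end{equation}
So $Y$ is compact, and each ray tends to $Y$ as $t\searrow t_0$. The finitely
many rays are parametrized by the continuous function $\tau$. Thus each is
relatively closed in $\Yb\setminus Y$, and hence each is relatively open in
$\Yb$.

For $t>t_0$, collapsing the tails of the rays retracts $\Yb$ onto the compact
set $\Yb\cap\{\tau\le t\}$. These sets are therefore connected, and so is their
nested intersection $Y$. If $t_0>0$, then $Y\subset\I\setminus\I_R$; so $Y$ is
finite and hence trivial. Finally, a non-hyperbolic stable component meets
neither $\I$ nor any separation line. So it lies in a fiber and is bounded.
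\end{proof}

\subsection*{Indifferent parameters}
One type of parabolic parameter needs a combinatorial preparation, modeled on
Schleicher's treatment of primitive roots in Multibrot sets \cite{S3}. We use
the following facts from \cite{SZ2} and \cite[Sections~2 and~3]{RS3}.

\smallskip
\noindent(E) \emph{Primitive parabolic maps.}
Suppose that at least two cycles of periodic rays land on a parabolic cycle of
period $p$; we then call the parameter \emph{primitive}. In this case $p\ge2$,
and exactly two periodic rays, of period $p$, land at each point of the cycle.
One of these pairs, $\s^-<\s^+$, is \emph{characteristic}: the other pairs lie
outside $[\s^-,\s^+]$. There is an \emph{intermediate address}
$\ad\in(\s^-,\s^+)$, consisting of $p-2$ integers, a half-integer and the
symbol $\infty$, such that each $z_n$ is joined to $\infty$ in the Fatou set by
a curve at vertical position $\sigma^{n\bmod p}(\ad)$. Let $J_k$ be the
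interval $(k\ad,(k+1)\ad)$. The \emph{itinerary} of $\rr$ is the sequence
$(u_k)$ with $\sigma^{k-1}(\rr)\in J_{u_k}$. Two periodic or preperiodic rays
land together if and only if their itineraries agree.

\smallskip
We write $\s^\pm=\ovl{w_\pm}$, where $w_\pm$ are words of length $p$.

\begin{lemma}[Ray pairs near a primitive parabolic point]\label{lem:pairs}
For a primitive parabolic parameter, there are periodic addresses
$\rr^-<\s^-$ and $\rr^+>\s^+$ such that, for each $j\ge0$, the rays at
$\rr_j^-:=w_-^j\rr^-$ and $\rr_j^+:=w_+^j\rr^+$ land together. The landing
points are distinct for different $j$, and the one for $j=0$ is repelling.
\end{lemma}
\begin{proof}
Let $P_k$ be the branch of $\sigma^{-1}$ with values in $J_k$. It sends $\rr$
to $k\rr$ if $\rr>\ad$ and to $(k+1)\rr$ otherwise, and it preserves cyclic
order. For a word $v=v_1\dots v_k$, put $P_v:=P_{v_1}\circ\dots\circ P_{v_k}$.
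Then $P_v(\rr)$ arises from $\rr$ by prefixing a word which depends only on $v$
and the first $p$ entries of $\rr$. Let $u_1u_2\ldots=\ovl u$ be the itinerary
of $\s^\pm$, where $u$ has length $p$.

First we show that the set $X$ of addresses with itinerary $\ovl u$ is
$\ell:=\{\s^-,\s^+\}$. Since $P_u(X)=X$, the map $P_u$ permutes the finitely
many initial words of length $p$ that occur in $X$. If $m$ is the order of this
permutation and $\rr\in X$, then all $\sigma^{pmi}(\rr)$ have the same initial
word. So $P_u^m$ prefixes the same word to each of them, and $\rr$ is periodic.
By (E), $\rr\in\ell$.

Put $\ell_k:=P_{u_1\dots u_k}(\ell)$. We say that $\ell_k$ \emph{surrounds}
$\ell$ if one of its elements is less than $\s^-$ and the other is greater than
$\s^+$. We claim that this happens for infinitely many $k$. Note that
$P_i(\s^+)<P_i(\s^-)$, and that $P_i$ maps the complement of $[\s^-,\s^+]$ onto
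the interval $I_i\subset J_i$ between these two addresses. Hence
\begin{equation}\label{eq:inside}
 \sigma^{k-1}(\ell)\subset I_{u_k}\quad\text{whenever $p\nmid k$.}
\end{equation}
For $k=1$, this says that $\ell_1$ surrounds $\ell$.

Suppose that $\ell_k$ surrounds $\ell$. The common itinerary of its elements
first differs from $\ovl u$ at some position $m>k$, so $\sigma^{m-1}(\ell_k)$
lies outside $J_{u_m}$. If $p\mid m$, then
$\sigma^{m-1}(\s^\pm)=P_{u_m}(\s^\pm)$, and $\sigma^{m-1}(\ell_k)$ lies in the
positively oriented arc from $\sigma^{m-1}(\s^-)$ to $\sigma^{m-1}(\s^+)$.
Applying $P_{u_1\dots u_{m-1}}$ gives $\ell_k\subset(\s^-,\s^+)$, which is
false. So $p\nmid m$. By \eqref{eq:inside}, $P_{u_m}(\ell)$ separates
$\sigma^{m-1}(\ell)$ from $\sigma^{m-1}(\ell_k)$ in the cyclic order. Thus
$\ell_m$ separates $\ell$ from $\ell_k$, and so it surrounds $\ell$. This
proves the claim.

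The elements of the $\ell_k$ have uniformly bounded entries, and their limits
as $k\to\infty$ lie in $X=\ell$. Let $N^\pm$ be the set of addresses that begin
with $w_\pm$. We can thus fix a surrounding pair $\ell_k$ whose lower element
is in $N^-$ and whose upper element is in $N^+$. The map $P_u$ acts on $N^\pm$
by prefixing $w_\pm$. So, for large $i$ and $v:=u_1\dots u_ku^i$, the map $P_v$
sends one of the sets $N^\pm$ into the part of $N^-$ below $\s^-$, and the
other into the part of $N^+$ above $\s^+$.

Hence $P_v^2$ has periodic fixed points $\rr^\pm\in N^\pm$ with $\rr^-<\s^-$
and $\rr^+>\s^+$. Both have itinerary $\ovl v\ne\ovl u$. They are not fixed by
$\sigma^p$, so their common landing point is not parabolic. Finally,
$\rr_j^\pm=P_u^j(\rr^\pm)$ have itinerary $u^j\ovl v$, and these itineraries
are distinct for different $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indifferent}]
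\emph{(Indifferent fibers are trivial.)}
We prove triviality; the other two claims then follow from
Theorems~\ref{thm:lc} and~\ref{thm:compact}. Suppose that the fiber $Y$ of an
indifferent parameter $c_0$ is not trivial. By Theorem~\ref{thm:compact}, $Y$
is a continuum. So it contains arbitrarily small nondegenerate continua
$K\ni c_0$. By Lemma~\ref{lem:finite}, we may assume that no parameter in
$K\setminus\{c_0\}$ is escaping, parabolic or postsingularly finite. By (B),
for $c\in K$ every periodic ray $g_{\rr}$ lands at a point $\beta_{\rr}(c)$.
This point is repelling and continuous in $c$, except at $c_0$ when
$\beta_{\rr}(c_0)$ is parabolic.

\smallskip
\emph{The irrational case.}
Let $\alpha(c)$ be the continuation of an indifferent periodic point of
$E_{c_0}$. Its multiplier $\mu(c)$ is holomorphic and nonconstant, and
$|\mu|\ge1$ on $K$. If $|\mu|\equiv1$ on $K$, then $\mu(K)$ would be a
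nondegenerate connected subset of the unit circle, and would contain a root of
unity. So $\alpha(c)$ is repelling for some $c\in K$. By
Theorem~\ref{thm:landing}, there is a periodic address $\rr$ for which the set
$\{c\in K\colon\beta_{\rr}(c)=\alpha(c)\}$ is nonempty. By (B), this set is
open and closed in $K$, so it contains $c_0$. But $\beta_{\rr}(c_0)$ is
repelling, a contradiction.

\smallskip
\emph{The parabolic case.}
Separation is a symmetric relation. So, by the irrational case, $K$ contains no
irrationally indifferent parameter. Thus all cycles are repelling on
$K\setminus\{c_0\}$. Let $K'$ be a component of $K\setminus\{c_0\}$; by
boundary bumping, $c_0\in\ovl{K'}$.

Let the parabolic cycle have period $p$ and a primitive $q$-th root of unity as
multiplier. For $c\in K'$, it splits into a set $X(c)$ of $p(q+1)$ fixed points
of $E_c^{pq}$, which comprises at least two cycles. By
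Theorem~\ref{thm:landing}, periodic rays land on each of these. The condition
$\beta_{\rr}(c)\in X(c)$ is open and closed in $K'$. If it holds, then letting
$c\to c_0$ shows that $\beta_{\rr}(c_0)$ cannot be repelling, so it is
parabolic. Hence $c_0$ is primitive, and its characteristic addresses satisfy
\begin{equation}\label{eq:distinct}
 \beta_{\s^-}(c)\ne\beta_{\s^+}(c)\qquad\text{for $c\in K'$.}
\end{equation}

Consider the ray pairs of Lemma~\ref{lem:pairs}. For $c\in K$, the singular
orbit meets neither a dynamic ray nor a repelling cycle. So all rays
$g_{\rr_j^\pm}$ land, and their closures move continuously over $K$. Landing
together is an open and closed condition for these rays. Hence the pairs form
disjoint curves $\Gamma_j$ for every $c\in K$. Let $\Sigma_j\supset\Gamma_j$ be
the simply connected domain between $\Gamma_{j-1}$ and $\Gamma_{j+1}$.

We have $\rr_j^-\nearrow\s^-$ and $\rr_j^+\searrow\s^+$. By (E), the singular
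orbit of $c_0$ therefore avoids $\Sigma_j$ for all large $j$. The points $z_n$
never meet the curves $\Gamma_i$ as $c$ varies in $K$, so the same holds for
every $c\in K$.

Fix $c\in K'$. Let $U^\pm$ be linearizing disks at
$\beta^\pm:=\beta_{\s^\pm}(c)$, with contracting branches
$L_\pm\colon U^\pm\to U^\pm$ of $E_c^{-p}$. Choose $t>0$ with
$g_{\s^\pm}((0,F^p(t)])\subset U^\pm$. By the continuity statement in (A), all
large $j$ satisfy
\[
 g_{\rr_j^\pm}([t,F^p(t)])\subset U^\pm,\qquad
 L_\pm\bigl(g_{\rr_j^\pm}(F^p(t))\bigr)=g_{\rr_{j+1}^\pm}(t).
\]
Fix a large $j$. By induction on $k$ and uniqueness of lifts, the segment
$g_{\rr_{j+k}^\pm}([F^{-pk}(t),F^p(t)])$ lies in $U^\pm$, and $L_\pm$ maps it
into $g_{\rr_{j+k+1}^\pm}$. In particular,
\[
 g_{\rr_{j+k}^\pm}(F^{-pk}(t))=L_\pm^k\bigl(g_{\rr_j^\pm}(t)\bigr)
 \longrightarrow\beta^\pm .
\]
Since $\Sigma_j$ avoids the singular orbit, there are branches $\psi_k$ of
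$E_c^{-pk}$ on $\Sigma_j$ with $\psi_k(\Gamma_j)=\Gamma_{j+k}$. We have just
shown that $\psi_k(g_{\rr_j^\pm}(t))\to\beta^\pm$. The $\psi_k$ omit $\beta^-$,
because $\beta^-$ is fixed by $E_c^p$ and does not lie in $\Sigma_j$. By
\eqref{eq:koebe}, convergence to $\beta^-$ at one point implies convergence to
$\beta^-$ at all points. So $\beta^-=\beta^+$, which contradicts
\eqref{eq:distinct}.
\end{proof}

\subsection*{Local connectivity}
Regions bounded by separation lines are unbounded. So, unlike for the
Mandelbrot set, they do not provide small connected neighborhoods. We also need
to know that the boundary of a hyperbolic component cannot run far out along a
ray and then return.

\begin{lemma}[Stable components near a trivial fiber]\label{lem:nofold}
Suppose that $c_0\in\B^*$ has trivial fiber. For every $\eps>0$ there is
$\delta\in(0,\eps)$ such that $D(c_0,\eps)$ contains
\begin{enumerate}
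\item every non-hyperbolic stable component that meets $D(c_0,\delta)$;
\item every compact subarc of the boundary of a hyperbolic component whose two
endpoints lie in $D(c_0,\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise there are arcs $K_k\subset\ovl{D(c_0,\eps)}$ which join points
$c_k'\to c_0$ to points $c_k\to c_\infty\in\partial D(c_0,\eps)$, of one of two
kinds. Either each $K_k$ lies in a non-hyperbolic stable component, or each
$K_k$ lies in an arc $A_k\subset\partial W_k$, where $W_k$ is a hyperbolic
component and both endpoints of $A_k$ tend to $c_0$. In the second case, no
component occurs infinitely often, because its boundary is a properly embedded
line. In either case, any given separation line meets only finitely many $K_k$.
So $c_\infty$ lies in the extended fiber of $c_0$. By \eqref{eq:Y}, we can
choose $\tau(c_0)<t<t'<\tau(c_\infty)$.

We will apply Corollary~\ref{cor:growth} to $K_k$, for all large $k$, with one
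sequence of potential $t$. Take $V=D(c_0,2r)$, where $r<1$, and $b_n$ from
Lemma~\ref{lem:potential}(a). Put
\[
 b_n':=(n+1)\bigl(b_n+r^{-n}+|c_0|+\eps+1\bigr).
\]
Then $\pot(b_n')=t$, and hypotheses (a) and (b) of the corollary hold with
$c_*=c_k'$. In the first case there are no flip cycles, so (c) holds as well.

In the second case, a flip cycle whose period differs from that of $W_k$ can
occur only at the root of $W_k$. Let $n+1$ be the period of $W_k$. For
$c\in\partial W_k$, let $a_0,\dots,a_n$ be the limits of the attracting
periodic points, and put $S(c):=a_0+\dots+a_n$. The cycle is indifferent, so
$\prod|a_j-c|=1$. Suppose that $|c-c_0|<r$. Then either some $a_j$ lies in $V$,
and all $|a_j|\le b_n$; or all $|a_j-c|\ge r$, and hence all
$|a_j-c|\le r^{-n}$. Thus $|S|<b_n'$ at both endpoints of $A_k$. By (C), $S$
maps $\partial W_k$ homeomorphically onto $i\R$. So $|S|<b_n'$ on all of $A_k$,
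and hypothesis (c) follows.

The corollary and Lemma~\ref{lem:potential}(c) now give $\tau(c_k)\ge t'>0$ for
large $k$. So $c_k$ escapes. But $c_k$ is stable or indifferent, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
\emph{(Trivial fibers and local connectivity.)}
Suppose that $Y=\{c\}$. Given $\eps$, take $\delta$ from
Lemma~\ref{lem:nofold}, and let $I$ be the straight segment from $c$ to a point
$c'\in\B\cap D(c,\delta)$. Each component of $I\setminus\B$ lies in a stable
component $W$, and its endpoints are joined by a connected subset of
$\partial W\cap\ovl{D(c,\eps)}$. If $W$ is hyperbolic, this subset is a
boundary arc. Otherwise it is all of $\partial W$, which is connected since $W$
is bounded and simply connected. The union of these sets with $I\cap\B$ is a
connected subset of $\B\cap\ovl{D(c,\eps)}$ containing $c$ and $c'$. So the
component of $c$ in $\B\cap\ovl{D(c,\eps)}$ is a neighborhood of $c$ in $\B$,
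as required.

Now suppose that $Y$ is not trivial. Indifferent fibers are trivial and
separation is symmetric, so $\Yb$ contains no indifferent parameter. It
therefore meets no separation line. We use only lines $\gamma$ which are simple
or entirely hyperbolic, and write $p(\gamma)$ for the parabolic parameter on a
simple line. Let $O(\gamma)$ be the side of $\gamma$ that does not contain
$\Yb$. These unbounded domains cover $\C\setminus\Yb$. By
Theorem~\ref{thm:compact}, $\Yb$ is the union of a compact set and finitely
many disjoint arcs to $\infty$. So $\C\setminus\Yb$ has only finitely many
components.

\smallskip
\textbf{Claim.} \emph{Two disjoint connected sets $C_1,C_2\subset\B$ which both
meet $Y$ cannot meet the same component of $\C\setminus\Yb$.}
\smallskip

Any finite collection of points of $Y$ at which $\B$ is locally connected has
pairwise disjoint connected neighborhoods in $\B$. Each of these contains an
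indifferent parameter, and hence meets $\C\setminus\Yb$. So the claim bounds
the number of such points, and implies the theorem.

To prove the claim, let $\NH$ be the set of non-hyperbolic parameters. It is
connected because $\B$ is. A simple line $\gamma$ meets $\NH$ only in
$p(\gamma)$, so $\NH\cap\ovl{O(\gamma)}$ is connected as well. Let $Z$ be the
union of the sets $\NH\cap O(\gamma)$ with $p(\gamma)\in C_1$. If $C_i$ meets
$O(\gamma)$, then it contains $p(\gamma)$. Hence $Z$ contains
$C_1\setminus\Yb$ and is disjoint from $C_2$.

Each set $\NH\cap O(\gamma')$ is contained in $Z$ or disjoint from it. This is
clear if the set is empty or if $p(\gamma')\in C_1$. Otherwise, $C_1$ is
disjoint from $\ovl{O(\gamma')}$. The connected set $\NH\cap\ovl{O(\gamma')}$
then avoids every line $\gamma$ with $p(\gamma)\in C_1$, so it lies in
$O(\gamma)$ as soon as it meets $O(\gamma)$.

The indicator function of $Z$ is thus locally constant on $\NH\setminus\Yb$. In
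particular, it is constant on the boundary of each hyperbolic component $W$,
and we extend it to $W$ by this constant. A domain $O(\gamma)$ either lies in
one hyperbolic component, or meets the boundary of every hyperbolic component
that it meets. So the extended function is constant on each $O(\gamma)$, and
hence on each component of $\C\setminus\Yb$. It equals $1$ on
$C_1\setminus\Yb$ and $0$ on $C_2\setminus\Yb$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mlc}]
\emph{(Exponential MLC.)}
If some fiber is not trivial, then by Theorem~\ref{thm:RS} it contains a
non-parabolic point of $\B^*$. This point lies on no separation line. By
Theorem~\ref{thm:indifferent}, neither does the parameter defining the fiber,
so the two have the same fiber. Hence (a) needs to be checked only at points of
$\B^*$. The equivalence of (a) and (b) now follows from Theorems~\ref{thm:lc}
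and~\ref{thm:RS}. By Theorem~\ref{thm:compact}, all rays of an extended fiber
land at $Y$ when $Y$ is trivial, so (a) implies (c). The converse is part of
Theorem~\ref{thm:RS}.
\end{proof}

\end{document}
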